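\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\numberwithin{equation}{section}

\DeclareMathOperator{\intr}{int}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{On branched coverings of spheres\\ with Cantor branch sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A branched covering is a continuous, discrete and open map between
manifolds of the same dimension. Whether its branch set can be
zero-dimensional in a dimension greater than two is a question going
back to Church and Hemmingsen. We show that for every $n\ge5$ there
is a branched covering $S^n\to S^n$ of degree $11$ whose branch set
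is a Cantor set.

The map is obtained by collapsing tamely embedded generalized
solenoids. These are acyclic and have acyclic $11$-fold coverings,
which is impossible for compact polyhedra.
\end{abstract}

\section{Introduction and motivations}\label{s:1}

Branched coverings are the topological models of holomorphic and
quasiregular maps. The branch set $B_f$ of a branched covering $f$
between $n$-manifolds consists of the points at which $f$ fails to be
a local homeomorphism. It has dimension at most $n-2$ by the theorem
of Chernavskii and V\"ais\"al\"a \cite{Ch,V}, and for a piecewise
linear map it is empty or has dimension exactly $n-2$.

How small a non-empty branch set can be is much less understood.
Church and Hemmingsen \cite{CH} studied in 1960 the possibility that
it is zero-dimensional for some $n\ge3$. The branch values would then
have to be wildly embedded, and the conjecture that this never
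happens for $n=3$ bears their names; see also \cite{He}. Church and
Timourian \cite{CT} noticed that dimension $n-4$ occurs for $n\ge5$:
one suspends the universal covering of the Poincar\'e sphere $n-3$
times and applies the double suspension theorem \cite{Ca}. Heinonen
and Rickman \cite{HR} constructed maps of $S^3$ whose branch sets
contain wild Cantor sets. Aaltonen and Pankka \cite{AP} proved that
the local monodromy group is perfect wherever the branch values have
dimension less than $n-2$. To our knowledge, no non-empty branch set
of dimension less than $n-4$ was known, and none of dimension zero
for any $n\ge3$.

We settle the question in all dimensions $n\ge5$: {\it there is a
branched covering $S^n\to S^n$ whose branch set is a Cantor set}
(Theorem \ref{thm:main}). Our method does not reach the dimensions
$3$ and $4$. In particular it leaves the three-dimensional conjecture
open.

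\medskip

There is a parallel in the work of Jiang, Wang, Zheng and Zhou
\cite{JWZZ} on tame solenoids. A compact polyhedron fixed pointwise
by an orientation reversing homeomorphism of $\R^3$ is planar. They
showed that this restriction disappears for a nested intersection of
thickened circles, provided that each solid torus is placed in the
previous one compatibly with a reflection. They then read the
properties of the limit from this defining sequence.

Here we meet another restriction on polyhedra. To create a branch
point in a covering of manifolds, one would like to collapse a
continuum together with its connected preimage. The local homology is
unchanged if both are acyclic. But an acyclic compact polyhedron has
no acyclic $d$-fold covering with $d>1$, because the covering has
Euler characteristic $d$. We remove this restriction by a construction resembling that of
\cite{JWZZ}. The circle is replaced by a $2$-complex, and each
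thickening is placed in the previous one compatibly with a covering,
so that the homology dies both in the base and in the covering.

Two further ingredients have known ancestors. Collapsing acyclic sets
which are not cell-like was studied by Daverman and Walsh \cite{DW},
and doubling each stage of a defining sequence is a familiar device
of decomposition theory \cite{D}. Our \S3 follows these ideas.
Iterating a homologically trivial self-map to escape a restriction on
finite complexes goes back at least to Conner and Floyd \cite{CF}.
The main new step is the self-map in Proposition \ref{prop:selfmap}.

\medskip

The paper is arranged in three further sections.

In \S2, we define patterns, their defining sequences and their
solenoids, and we state the recognition theorems to be used.

In \S3, we show that collapsing all the solenoids of a pattern always
produces the Euclidean space.

In \S4, we construct a pattern which is covered by another pattern,
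and deduce the main result. We also obtain branch sets of all
dimensions below $n-4$.

\medskip

Homology has integer coefficients unless others are shown, and simply
connected spaces are understood to be path connected. We refer to
\cite{D} for decompositions of manifolds and to \cite{Br} for the
homology of groups.

\section{Patterns and their solenoids, Preliminaries}\label{s:2}

\subsection{Definitions of patterns and defining sequences}

We fix $n\ge5$ throughout.

\begin{defn}
A continuous map $f:M\to N$ between topological $n$-manifolds is a
{\it branched covering} if it is open and its point inverses are
discrete. Its {\it branch set} $B_f$ is the set of points of $M$ at
which $f$ is not a local homeomorphism.
\end{defn}

\begin{defn}\label{defn:pattern}
A {\it pattern} is a triple $(W,e_0,e_1)$ such that

(1) $W$ is a compact, connected, orientable smooth $n$-manifold which
is a regular neighborhood of a $2$-dimensional polyhedron, its {\it
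spine};

(2) $e_0,e_1:W\to\intr W$ are smooth embeddings with disjoint images;

(3) each $e_i$ induces an isomorphism on $\pi_1$ and the zero map on
$H_j$ for all $j>0$.
\end{defn}

\begin{defn}\label{defn:blocks}
Let $(W,e_0,e_1)$ be a pattern.

(1) Take copies $W^0,W^1,\dots$ of $W$ and identify $W^k$ with a
subset of $W^{k+1}$ by $e_0$. Their union is an open orientable
$n$-manifold $E$.

(2) A {\it block} is a subset $A=e_{i_1}\cdots e_{i_m}(W)$ of some
$W^k$, where $m\ge0$. Its {\it children} are the two blocks
$e_{i_1}\cdots e_{i_m}e_i(W)$, $i=0,1$. Its {\it layer} is what
remains after the interiors of its children are removed. We write
$A^{(m)}$ for the union of the $2^m$ blocks which lie $m$ generations
below $A$.

(3) A {\it defining sequence} is a sequence of blocks
$A_0\supset A_1\supset\cdots$, each a child of the previous one. Its
intersection $\Sigma$ is a {\it solenoid} of the pattern. The union
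of all the solenoids is denoted by $\Lambda$.
\end{defn}

The terms in (3) are borrowed from \cite{JWZZ}, where the blocks are
solid tori and the embeddings are thick braids.

Any two blocks are nested or disjoint, so distinct solenoids are
disjoint. We have $\Lambda\cap A=\cap_{m\ge0}A^{(m)}$ for each block
$A$, so $\Lambda$ is closed in $E$. Its complement is the union of
the layers, which are glued along their boundaries according to a
trivalent tree.

\begin{lem}\label{lem:layers}
(1) Layers and boundaries of blocks are connected. If $L$ is a finite
connected union of layers, then the inclusion of each boundary
component in $L$ induces an isomorphism on $\pi_1$.

(2) Each solenoid has the \v Cech cohomology of a point, with any
constant coefficients.
\end{lem}

\begin{proof}
(1) A spine has codimension at least three, so its removal affects
neither connectedness nor $\pi_1$. The complement of the spine in $W$
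deformation retracts to $\partial W$, and the complement of its two
images under $e_0,e_1$ deformation retracts to the layer $Y$ of $W$.
Hence $\partial W$ and $Y$ are connected, and their inclusions in $W$
induce isomorphisms on $\pi_1$. By Definition \ref{defn:pattern} (3),
all three boundary components of $Y$ have the asserted property. The
case of a general $L$ follows by van Kampen's theorem.

(2) The \v Cech cohomology of $\cap_jA_j$ is the direct limit of the
cohomology groups of the connected manifolds $A_j$. Each inclusion
$A_{j+1}\subset A_j$ is zero on reduced homology. By the universal
coefficient theorem, a composite of two such inclusions is zero on
reduced cohomology.
\end{proof}

\subsection{Recognition of manifolds}

A metric space $X$ has the {\it disjoint disks property} if any two
maps $D^2\to X$ can be approximated arbitrarily closely by maps with
disjoint images. We collect the known results that we need in one
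statement.

\begin{thm}\label{thm:known}
Let $X$ be a connected, locally compact, separable metric space of
finite dimension, and let $n\ge5$.

(1) Suppose that $X$ has a basis of simply connected open sets.
Suppose also that each compact neighborhood $K$ of a point contains a
compact neighborhood $K'$ of that point such that $K'\subset K$
induces zero on reduced \v Cech homology. Then $X$ is an ANR.

(2) Suppose that $X$ is an ANR with the disjoint disks property, that
$H_*(X,X\setminus x)\cong H_*(\R^n,\R^n\setminus0)$ for all $x\in X$,
and that some non-empty open subset of $X$ is a manifold. Then $X$ is
a topological $n$-manifold.

(3) Suppose that $X$ is a contractible topological $n$-manifold
without boundary, and that every compact set in $X$ lies in a compact
set with simply connected complement. Then $X$ is homeomorphic to
$\R^n$.
\end{thm}

In (1), the local Hurewicz theorem \cite{N} shows that $X$ is locally
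$k$-connected for all $k$, and such a space of finite dimension is an
ANR \cite{Bo}. Part (2) combines Quinn's resolution theorem \cite{Q}
with Edwards' approximation theorem \cite{E,D}. We use it only when
the non-manifold set has dimension at most zero, a case treated in
\cite{CBL}. Part (3) is the topological form \cite{L} of a theorem of
Stallings.

\section{Collapsing the solenoids}\label{s:3}

\subsection{The quotient space}

Fix a pattern. Let $X$ be the space obtained from $E$ by collapsing
each solenoid to a point. Let $\pi:E\to X$ be the quotient map, and
put $C=\pi(\Lambda)$. For a block $A$ write
$$U_A=\pi(\intr A),\qquad \widehat A=\pi(A).$$

If $\{A_j\}$ is a defining sequence of $\Sigma$, the sets $\intr A_j$
are saturated and form a neighborhood basis of $\Sigma$. As $\Lambda$
is closed, the decomposition is upper semicontinuous. Thus $\pi$ is a
closed map with compact point inverses, and $X$ is locally compact,
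separable and metrizable. We fix a metric on $X$. The open sets
$U_{A_j}$ form a neighborhood basis of the point $\pi(\Sigma)$.

Each $C\cap\widehat A$ is homeomorphic to $\{0,1\}^{\mathbb N}$ and
is open in $C$. The set $X\setminus C$ is open and dense, and we
identify it with the smooth manifold $E\setminus\Lambda$. By the
countable sum theorem, $\dim X=n$.

\begin{thm}\label{thm:euclid}
For every pattern, $X$ is homeomorphic to $\R^n$.
\end{thm}

We verify the hypotheses of Theorem \ref{thm:known} in three lemmas.

\subsection{Loops and disks}

The first lemma says that a loop can be contracted through any
prescribed point of $C$.

\begin{lem}\label{lem:fill}
Let $A$ be a block and $x\in C\cap U_A$. Then $U_A\setminus C$ and
$U_A$ are path connected, and every loop in $U_A\setminus C$ bounds a
singular disk in $(U_A\setminus C)\cup\{x\}$.
\end{lem}

\begin{proof}
Let $A=A_0\supset A_1\supset\cdots$ be the defining sequence of
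$\pi^{-1}(x)$. For $m\ge1$, the set $L_m=A\setminus\intr A^{(m)}$ is
a finite connected union of layers. The set $U_A\setminus C$ is the
increasing union of the sets $L_m\setminus\partial A$, so it is path
connected. A ray which crosses the layers of $A_1,A_2,\dots$ in turn
converges to $x$. Since $x$ is arbitrary, $U_A$ is path connected.

A loop in $U_A\setminus C$ lies in some $L_m\setminus\partial A$. By
Lemma \ref{lem:layers} (1), it is freely homotopic there to a loop in
$\partial A_m$. That loop is homotopic in the layer of $A_m$ to a
loop in $\partial A_{m+1}$, and so on. These homotopies form a map
$S^1\times[0,\infty)\to U_A\setminus C$ which, for each $j$, sends
some $S^1\times[t,\infty)$ into $U_{A_j}$. It therefore extends to
the disk $(S^1\times[0,\infty))\cup\{\infty\}$ by sending $\infty$ to
$x$.
\end{proof}

Call an open subset of $X$ {\it basic} if it is some $U_A$ or an open
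$n$-ball in $X\setminus C$. Such sets form a basis of $X$.

\begin{lem}\label{lem:disks}
(1) Every basic set is simply connected.

(2) Every loop in $X$ can be approximated by loops in $X\setminus C$,
and $X$ has the disjoint disks property.
\end{lem}

\begin{proof}
Let $T$ be a dense subset of $C$ and let $K\subset X$ be compact.
Cover $K$ by finitely many small basic sets and use a Lebesgue number.
Lemma \ref{lem:fill} then gives the following property.

\medskip
$(*)$ For each $\varepsilon>0$ there is $\delta>0$ such that, in the
$\delta$-neighborhood of $K$, two points of $X\setminus C$ at
distance less than $\delta$ are the ends of a path in $X\setminus C$
of diameter less than $\varepsilon$, and a loop in $X\setminus C$ of
diameter less than $\delta$ is the boundary of a singular disk in
$(X\setminus C)\cup T$ of diameter less than $\varepsilon$.
\medskip

(1) It suffices to treat $U=U_A$. Let $\gamma:\partial D^2\to U$ be a
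loop. Choose a locally finite triangulation of $\intr D^2$ whose
simplices have diameters tending to zero, and in which $0$ is not a
vertex. Send each vertex $v$ to a point of $U\setminus C$ within
distance $1-|v|$ of $\gamma(v/|v|)$. By Lemma \ref{lem:fill} we can
extend over the edges with values in $U\setminus C$, and then over
the triangles with values in $U$. By $(*)$, with $K$ the image of
$\gamma$, these extensions can be chosen so that the diameters of
their images tend to zero. Together with $\gamma$ they form a
continuous map $D^2\to U$.

(2) Let $g:D^2\to X$ be a map, and take a fine finite triangulation
of $D^2$. Send each vertex $v$ to a point of $X\setminus C$ close to
$g(v)$, and extend over the edges and the triangles by $(*)$. This
approximates $g$ by a map into $(X\setminus C)\cup T$. For a loop
only the edges are needed, and the approximation misses $C$.

Since $C$ has no isolated points, it has two disjoint dense subsets
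$T_1,T_2$. Given $g_1,g_2:D^2\to X$, approximate $g_i$ by a map
$g_i'$ into $(X\setminus C)\cup T_i$. Then
$g_1'(D^2)\cap g_2'(D^2)$ is a compact subset of the smooth manifold
$X\setminus C$. As $2+2<n$, a small general position adjustment near
the preimages of this set makes the two images disjoint.
\end{proof}

\subsection{Local homology}

\begin{lem}\label{lem:anr}
The space $X$ is an ANR, and $\pi:\pi^{-1}(U)\to U$ induces an
isomorphism on singular homology for every open $U\subset X$.
\end{lem}

\begin{proof}
Let $A$ be a block. For $m\ge1$ let $Q_m$ be obtained from $A$ by
collapsing each component of $A^{(m)}$ to its own point. Then $Q_m$
is a compact polyhedron and $\widehat A=\varprojlim Q_m$. Each
collapsed block is connected and carries $\pi_1(A)$, so $Q_m$ is
simply connected. For $i\ge2$ we have $H_i(Q_m)=H_i(A,A^{(m)})$.
Hence Definition \ref{defn:pattern} (3) gives exact sequences
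$$0\to H_i(A)\to H_i(Q_m)\to H_{i-1}(A^{(m)}).$$
The maps $H_{i-1}(A^{(m+1)})\to H_{i-1}(A^{(m)})$ vanish as well.
Passing to the inverse limit, we see that
$\pi_*:H_i(A)\to\check H_i(\widehat A)$ is an isomorphism for
$i\ge2$. The reduced \v Cech homology of $\widehat A$ is zero in
degrees $0$ and $1$.

So if $A'$ is a child of $A$, the inclusion
$\widehat{A'}\subset\widehat A$ is zero on reduced \v Cech homology.
This verifies the homological hypothesis of Theorem \ref{thm:known}
(1) at the points of $C$, and elsewhere $X$ is a manifold. By Lemma
\ref{lem:disks} (1), $X$ is an ANR.

By Lemma \ref{lem:layers} (2) and the Vietoris--Begle theorem, the
closed map $\pi^{-1}(U)\to U$ induces an isomorphism on \v Cech
cohomology over every field. Both spaces are ANRs, so the same holds
for singular cohomology over every field, and hence for integral
singular homology.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:euclid}]
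For $x\in X$, Lemma \ref{lem:anr} and Alexander duality give
$$H_i(X,X\setminus x)\cong H_i(E,E\setminus\pi^{-1}(x))
 \cong\check H^{n-i}(\pi^{-1}(x)).$$
By Lemma \ref{lem:layers} (2), this is $\Z$ for $i=n$ and zero
otherwise. In view of Lemma \ref{lem:disks} (2) and Theorem
\ref{thm:known} (2), $X$ is an $n$-manifold without boundary.

The space $X$ is the increasing union of the simply connected open
sets $U_{W^k}$. For $i>0$ we have
$H_i(X)\cong H_i(E)=\varinjlim H_i(W^k)=0$. Hence $X$ is
contractible.

It remains to see that $O_k=X\setminus\pi(W^k)$ is simply connected.
The layers outside $W^k$ form a subtree of the tree of layers. So
$O_k\setminus C$ is connected, and therefore the manifold $O_k$ is
path connected. By Lemma \ref{lem:disks} (2), any loop in $O_k$ is
homotopic in $O_k$ to a loop missing $C$. The new loop lies in a
finite connected union of layers outside $W^k$. Let $B$ be the child
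of $W^{k+1}$ other than $W^k$, and enlarge the union to include the
layer of $B$. By Lemma \ref{lem:layers} (1) this layer carries the
fundamental group of the union, so the loop is homotopic in $O_k$
into $U_B$. There it is null-homotopic. Now Theorem \ref{thm:known}
(3) applies.
\end{proof}

\section{Coverings of patterns and branch sets}\label{s:4}

\subsection{A self-map of a 2-complex}

Let $G$ be the preimage of the alternating group
$\mathfrak A_{11}\subset SO(11)$ in $Spin(11)$, and let $H\subset G$
be the preimage of $\mathfrak A_{10}$, a subgroup of index $11$. By
Schur's theorem \cite{S}, for $m\ge8$ the preimage of $\mathfrak A_m$
in $Spin(m)$ is the universal central extension of $\mathfrak A_m$.
Therefore
\begin{equation}\label{eq:superperfect}
H_1(G)=H_2(G)=H_1(H)=H_2(H)=0.
\end{equation}
Let $P$ be the $2$-complex of a finite presentation of $G$, and let
$\widetilde P\to P$ be the $11$-fold covering corresponding to $H$.

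\begin{prop}\label{prop:selfmap}
There is a map $\theta:P\to P$, with a lift
$\tilde\theta:\widetilde P\to\widetilde P$, such that both $\theta$
and $\tilde\theta$ induce the identity on $\pi_1$ and the zero map on
$H_j$ for all $j>0$.
\end{prop}

Two algebraic lemmas are needed. Let $V=\Z^{11}$ be the permutation
module of $G$, and let $V_0\subset V$ consist of the vectors with
coordinate sum zero. We regard them as left or right modules, by
using column or row vectors. Let $R$ be the image of $\Z G$ in the
ring of $11\times11$ integer matrices, that is, the span of the even
permutation matrices.

\begin{lem}\label{lem:ring}
There is an isomorphism $R\cong V\oplus V_0^{\,9}$ of left
$R$-modules, and also one of right $R$-modules. In particular the
left $R$-module $\Z=V/V_0$ has projective dimension at most one.
\end{lem}

\begin{proof}
We claim that $R$ consists of all integer matrices whose row sums and
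column sums have one common value. Every element of $R$ has this
property. Conversely, such a matrix becomes non-negative when a
multiple of the all-ones matrix is added. By K\"onig's theorem, both
the result and the all-ones matrix are sums of permutation matrices.
As $R$ is a ring containing the even permutations, the claim will
follow once $R$ contains a transposition.

For disjoint transpositions $s,t$ we have the matrix identity
$(1-s)(1-t)=0$, so $s+t=1+st\in R$. Any two transpositions $s,s'$ are
disjoint from a third one, so $s-s'\in R$. Hence
$$(12)+(13)=\big((12)+(34)\big)+\big((13)-(34)\big)\in R.$$
We also have the matrix identity
$$(12)+(13)+(23)=1+(123)+(132).$$
Thus $(23)\in R$, and the claim is proved.

Now send a matrix in $R$ with columns $a_1,\dots,a_{11}$ to
$$(a_1,\ a_2-a_1,\ \dots,\ a_{10}-a_1)\in V\oplus V_0^{\,9}.$$
This is a map of left $R$-modules. It is bijective, since ten columns
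with a common sum $\sigma$ extend to an element of $R$ in exactly one
way, namely by $a_{11}=\sigma(1,\dots,1)^T-a_1-\cdots-a_{10}$. For
the right module structure use rows. Finally $V$ and $V_0$ are
projective, being summands of $R$, so $0\to V_0\to V\to\Z\to0$ is a
projective resolution.
\end{proof}

\begin{lem}\label{lem:vanish}
$H_1(G;M)=H_2(G;M)=0$ for each of the right modules $M=V,V_0,R$.
\end{lem}

\begin{proof}
We first show that $H_3(H)\to H_3(G)$ is onto. Its image contains
$11\cdot H_3(G)$ by the transfer, so it is enough to show that the
finite group $H_3(G)$ has no $11$-torsion.

Identify the eleven letters with $\Z/11$. There is a Sylow
$11$-subgroup $S$ of $G$ which maps isomorphically to the group of
translations. Multiplication by $4$ is the square of a permutation,
hence is even. A lift of it to $G$ conjugates $S$ by $s\mapsto s^4$,
and so acts on $H_3(S)=\Z/11$ as multiplication by $16$. Inner
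automorphisms act trivially on $H_3(G)$. Therefore the image of
$H_3(S)$, which is the $11$-primary part of $H_3(G)$, is annihilated
by $15$. Hence it is zero.

By Shapiro's lemma $H_i(G;V)=H_i(H)$, which settles the case $M=V$ by
\eqref{eq:superperfect}. We also have the exact sequence
$$H_{i+1}(H)\to H_{i+1}(G)\to H_i(G;V_0)\to H_i(H).$$
For $i=1,2$ the first map is onto and the last group is zero. This
settles $M=V_0$, and the case $M=R$ follows from Lemma
\ref{lem:ring}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:selfmap}]
Let $C_2\to C_1\to C_0$ be the cellular chain complex of the
universal covering of $P$. It consists of free left $\Z G$-modules,
and $\pi_2(P)=\ker(C_2\to C_1)$. Put
$$F_i=R\otimes_{\Z G}C_i,\qquad Z=\ker(F_2\to F_1)=H_2(P;R),$$
and let $q:C_2\to F_2$ be the map $c\mapsto1\otimes c$.

We have $H_1(P;R)=H_1(G;R)=0$ by Lemma \ref{lem:vanish}. Also
$H_0(P;R)=R\otimes_{\Z G}\Z$ is the module $\Z$ of Lemma
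\ref{lem:ring}: it is generated by $1\otimes1$ as an abelian group,
and the common row sum maps it onto $\Z$. So there is an exact
sequence of left $R$-modules
$$0\to Z\to F_2\to F_1\to F_0\to\Z\to0,$$
in which the $F_i$ are free. By Lemma \ref{lem:ring} the image of
$F_1$ in $F_0$ is projective. Then the image of $F_2$ is a summand of
$F_1$, so it is projective too. Consequently there is an $R$-linear
retraction $r:F_2\to Z$.

Extend $C_*$ to a free resolution of $\Z$ by mapping a free module
onto $\pi_2(P)$. Since $\Z G\to R$ is onto, this shows that
$H_2(G;R)=Z/q(\pi_2(P))$. By Lemma \ref{lem:vanish},
$q(\pi_2(P))=Z$. As $C_2$ is free, there is a $\Z G$-linear map
$$\eta:C_2\to\pi_2(P)\qquad\text{with}\qquad q\eta=rq.$$

Let $\theta$ be the identity on the $1$-skeleton of $P$. On each
$2$-cell $c$, pinch off a $2$-sphere, map the remaining disk onto
$c$, and map the sphere by $-\eta(c)$. Then $\theta$ induces the
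identity on $\pi_1$, and so does its lift $\tilde\theta$ which fixes
the $1$-skeleton of $\widetilde P$. The map induced by $\theta$ on
$C_2$ is $1-\eta$. Hence the map induced on $F_2$ is $1-r$, which
vanishes on $Z=H_2(P;R)$.

The right $G$-module $V$ is a summand of $R$. So $\theta$ induces
zero on $H_2(P;V)$, which says that $\tilde\theta$ induces zero on
$H_2(\widetilde P)$. The map $H_2(\widetilde P)\to H_2(P)$ is onto,
because its cokernel embeds in $H_1(P;V_0)=H_1(G;V_0)=0$. So $\theta$
induces zero on $H_2(P)$ as well. All other homology groups of $P$
and $\widetilde P$ in positive degrees vanish, by
\eqref{eq:superperfect} and by dimension.
\end{proof}

\begin{rem}
The inverse limits of $(P,\theta)$ and $(\widetilde P,\tilde\theta)$
are acyclic continua, and the second is an $11$-fold covering of the
first. A non-trivial regular finite covering could not serve here,
since by Smith theory a group of prime order cannot act freely on an
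acyclic compactum of finite dimension.
\end{rem}

\subsection{Examples of branched coverings}

We now turn $\theta$ into embeddings.

\begin{prop}\label{prop:cover}
For every $n\ge5$ there are $n$-dimensional patterns $(W,e_0,e_1)$
and $(\widetilde W,\tilde e_0,\tilde e_1)$, and an $11$-fold covering
$p:\widetilde W\to W$, such that
$$p\,\tilde e_i=e_i\,p\qquad\text{and}\qquad
 \tilde e_i(\widetilde W)=p^{-1}(e_i(W)),\qquad i=0,1.$$
\end{prop}

\begin{proof}
Triangulate $P$, embed it in $\R^n$ by general position, and let $W$
be a smooth regular neighborhood of it. Composing $\theta$ with the
retraction $W\to P$ gives a map $W\to\intr W$. Since $W$ is
parallelizable and has non-empty boundary, this map is homotopic to
an immersion. Indeed, a map from a connected open manifold which is
covered by a fiberwise isomorphism of tangent bundles is homotopic to
a local diffeomorphism \cite{P}, and we apply this to $W$ with an
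open collar added.

Two copies of the immersion give an immersion
$W\sqcup W\to\intr W$. As $2+2<n$, a $C^1$-small perturbation makes
it injective on $P\sqcup P$. It is then an embedding on a
neighborhood of $P\sqcup P$. Shrinking both copies of $W$ into this
neighborhood by isotopies, we get disjoint embeddings $e_0,e_1$, each
homotopic to $\theta$. They form a pattern by Proposition
\ref{prop:selfmap}.

Let $p:\widetilde W\to W$ be the covering corresponding to $H$, so
that $\widetilde W$ is a regular neighborhood of $\widetilde P$. The
homotopy from $\theta$ to $e_i$ lifts to a homotopy from
$\tilde\theta$ to a map $\tilde e_i$ with $p\tilde e_i=e_ip$. Since
$e_i$ is onto on $\pi_1$, the set $p^{-1}(e_i(W))$ is connected. Thus
$\tilde e_i:\widetilde W\to p^{-1}(e_i(W))$ is a map between two
connected $11$-fold coverings of $e_i(W)$, and so it is a
diffeomorphism. By Proposition \ref{prop:selfmap} again,
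$(\widetilde W,\tilde e_0,\tilde e_1)$ is a pattern.
\end{proof}

Everything is now in place for the main theorem.

\begin{thm}\label{thm:main}
For every $n\ge5$ there is a branched covering $f:S^n\to S^n$ of
degree $11$ whose branch set $B_f$ is a Cantor set. Moreover, $f$ is
injective on $B_f$ and $f^{-1}(f(B_f))=B_f$.
\end{thm}

\begin{proof}
Take the two patterns of Proposition \ref{prop:cover}, and mark the
objects belonging to the second one with a tilde. Since
$p\tilde e_0=e_0p$ and $\tilde e_0(\widetilde W)=p^{-1}(e_0(W))$, the
copies of $p$ fit together to an $11$-fold covering
$p:\widetilde E\to E$. The preimage of each block $A$ is a single
block $\widetilde A$, and $A\mapsto\widetilde A$ is a bijection
respecting children. So the preimage of each solenoid is a single
solenoid, and $p$ descends to a continuous map
$$f:\widetilde X\to X.$$
It satisfies $f^{-1}(C)=\widetilde C$, it maps $\widetilde C$
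bijectively to $C$, and over $X\setminus C$ it is an $11$-fold
covering. The preimage of $\pi(W^k)$ is the compact set
$\tilde\pi(\widetilde W^k)$, so $f$ is proper. By Theorem
\ref{thm:euclid} both spaces are homeomorphic to $\R^n$. Hence $f$
extends to a map of their one-point compactifications, which we still
denote by $f:S^n\to S^n$.

All point inverses of $f$ are finite. Outside
$\widetilde C\cup\{\infty\}$ the map is a local homeomorphism. A
point of $\widetilde C$ has a neighborhood basis of sets
$U_{\widetilde A}$, and $f$ maps $U_{\widetilde A}$ onto the open set
$U_A$. The point $\infty$ has the neighborhood basis
$S^n\setminus\tilde\pi(\widetilde W^k)$, and $f$ maps these sets onto
the open sets $S^n\setminus\pi(W^k)$. So $f$ is open, and it is a
branched covering. Its degree is $11$ for a suitable choice of
orientations.

Each of the neighborhoods just listed contains entire point inverses
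with $11$ elements. Therefore
$$B_f=\widetilde C\cup\{\infty\}.$$
This set is the one-point compactification of an increasing union of
open and closed Cantor subsets of $\widetilde C$. It is compact,
metrizable, zero-dimensional and without isolated points, so it is a
Cantor set. The last assertion has been seen above.
\end{proof}

\begin{exam}
(1) By Lemma \ref{lem:layers} (1), the map of Theorem \ref{thm:main}
has $\pi_1(S^n\setminus f(B_f))\cong G$ and
$\pi_1(S^n\setminus B_f)\cong H$. So both Cantor sets are wild. The
monodromy group over each $U_A$ is the perfect group
$\mathfrak A_{11}$, in agreement with \cite{CH} and \cite{AP}.

(2) Let $0\le k\le n-5$. The $k$-fold suspension of the map
$f:S^{n-k}\to S^{n-k}$ of Theorem \ref{thm:main} is a branched
covering of $S^n$. Its branch set is the $k$-fold suspension of a
Cantor set, which has dimension $k$. Dimension $n-4$ is realized by
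\cite{CT}, and dimension $n-2$ by suspending $z\mapsto z^2$. Thus for
$n\ge5$ every integer from $0$ to $n-2$, with the possible exception
of $n-3$, is the dimension of the branch set of a branched covering
$S^n\to S^n$.

(3) Every connected $n$-manifold $N$ with $n\ge5$ is the target of a
surjective branched covering with connected domain and Cantor branch
set. To see this, choose an evenly covered smooth closed ball in
$X\setminus C$. Replace it, and each of its eleven preimages, by a
copy of $N$ with the interior of a locally flat ball removed, and
extend $f$ by the identity on these copies.
\end{exam}

\end{document}
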